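\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\wt}{\widetilde}
\newcommand{\pf}{\noindent{\bf Proof}\ \ }

\begin{document}

\title{Determination of a Riemannian manifold from\\ the early arrivals of electromagnetic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a smooth compact Riemannian manifold $\Omega$ of dimension $n\ge2$ we consider the system
\begin{align*}
& e_{tt}+\delta d\,e=0 && \text{in } \R\times\Omega,\\
& e=0 && \text{for } t\ll0,\\
& \iota^*e=f && \text{on } \R\times\partial\Omega
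\end{align*}
for $k$-forms. It includes the Maxwell system and the scalar wave equation. The kernel $R(t,x,y)$ of its response operator vanishes until the first arrival $t=\dist(x,y)$.

The boundary control method reaches the depth $T$ with records of length $2T$. We prove that on a simple manifold {\it arbitrarily short} records reach every depth. For any $\varepsilon>0$, the values of $R$ for $t<\dist(x,y)+\varepsilon$, with the sources $y$ in one arbitrarily small patch, determine $\Omega$ among all compact manifolds. The corresponding statement for the arrival times alone is Michel's conjecture.

The result follows from a monodromy theorem, valid for all manifolds and all recording deadlines: the metric is determined along every path that can be contracted to a boundary point through paths meeting the deadline. An example shows that contractibility cannot be omitted.
\end{abstract}

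\setcounter{section}{-1}
\section{Introduction}

\subsection{Maxwell system}
Throughout, $(\Omega,g)$ is a compact connected oriented $C^\infty$ Riemannian manifold of dimension $n\ge2$ with nonempty boundary $\Gamma$. We write $\iota:\Gamma\to\Omega$ for the inclusion, and $d,\delta,\star$ for the exterior derivative, the codifferential and the Hodge operator. Fix $k$ with $0\le k\le n-1$. A {\it control} $f$ is a smooth time-dependent $k$-form on $\Gamma$, compactly supported in time. It produces the {\it wave} $e=e^f$ defined by
\begin{align}
\label{sys1}& e_{tt}+\delta d\,e=0 && \text{in } \R\times\Omega,\\
\label{sys2}& e=0 && \text{for } t\ll0,\\
\label{sys3}& \iota^*e=f && \text{on } \R\times\Gamma .
\end{align}
For $n=3$, $k=1$ this is the Maxwell system $e_t={\rm curl}\,h$, $h_t=-{\rm curl}\,e$ with $h$ eliminated. For $k=0$ it is the wave equation with Dirichlet control.

The {\it response operator} is
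$$Rf:=\iota^*\star d e^f .$$
In the Maxwell case, $Rf$ is the tangential part of $-h_t$. Since $R$ commutes with time shifts, it has a distribution kernel $R(t,x,y)$, the record at $x\in\Gamma$ of a pulse emitted from $y\in\Gamma$ at time zero. Waves travel with unit speed, so
$$R(t,x,y)=0\qquad\text{for } t<\dist(x,y).$$

\subsection{Main results}
Belishev and Demchenko \cite{BD} proved for the Maxwell system that the part $t<2T$ of the kernel determines the layer $\{\dist(\cdot,\Gamma)<T\}$. Their method works with echoes, so the length of the record grows with the depth. Travel time tomography goes to the other extreme and keeps only the instant at which each record begins. We study the question between these two: {\bf what is determined if every record is cut off an arbitrarily short time after the first arrival?}

Let $(\wt\Omega,\wt g)$ be a second manifold as in sec.~0.1, with the same oriented boundary $\Gamma$ and with response operator $\wt R$. Nothing is assumed about its topology, its geodesics or the metric it induces on $\Gamma$.

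Recall that a metric on $\Omega$ is {\it simple} if $\Gamma$ is strictly convex and $\exp_z:\exp_z^{-1}(\Omega)\to\Omega$ is a diffeomorphism for each $z\in\Omega$.

\begin{theorem}\label{T1}
Let $g$ be simple, let $\sigma\subset\Gamma$ be a nonempty open set, and let $\varepsilon>0$. If
\begin{equation}\label{early}
R(t,x,y)=\wt R(t,x,y)\qquad\text{for } x\in\Gamma,\ \ y\in\sigma,\ \ t<\dist(x,y)+\varepsilon ,
\end{equation}
then there is an isometry of $\Omega$ onto $\wt\Omega$ that is the identity on $\Gamma$.

More generally, the conclusion holds for an arbitrary metric $g$ if $g\le g_0$ for some simple metric $g_0$, and the distance in \eqref{early} is that of $g_0$.
\end{theorem}

This is a case of a principle that needs no geometric assumptions. A {\it deadline} is a lower semicontinuous function $\phi:\Gamma\times\Gamma\to[0,\infty)$. We say that $R$ and $\wt R$ {\it agree before $\phi$} if their kernels coincide on the open set $\{t<\phi(x,y)\}$. The value $\phi(x,y)=0$ means that nothing is measured for the pair $(x,y)$.

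A rectifiable path $c:[0,1]\to\Omega$ with ends on $\Gamma$ is {\it admissible} if its length satisfies
$$|c|<\phi(c(1),c(0)).$$
These are the routes by which a signal can arrive in time to be recorded. An {\it admissible family} is a family $\{c_\lambda\}_{\lambda\in K}$ of admissible paths such that $c_\lambda(s)$ is continuous in $(\lambda,s)$ and $|c_\lambda|$ is continuous in $\lambda$. Here $K$ is a compact connected Hausdorff space.

A {\it local isometry} is a metric-preserving local diffeomorphism of manifolds with boundary. We call a path $c$ {\it matched} if some germ of a local isometry $\Omega\to\wt\Omega$ at $c(0)$ can be continued along $c$, in the sense of analytic continuation, and both the initial and the final germ are the identity on $\Gamma$. Thus the two media coincide near a matched path.

\begin{theorem}\label{T2}
Let $R$ and $\wt R$ agree before a deadline $\phi$. Then every constant admissible path is matched. If one path of an admissible family is matched, then all of them are.
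\end{theorem}

\begin{corollary}\label{C1}
Let $R$ and $\wt R$ agree before $\phi$, and let $\{c_\lambda\}$ be an admissible family containing a constant path. Suppose that the map $(\lambda,s)\mapsto c_\lambda(s)$ is onto $\Omega$ and has connected fibers, and that every point of $\Gamma$ is an end of some $c_\lambda$. Then there is an isometry of $\Omega$ onto $\wt\Omega$ that is the identity on $\Gamma$.
\end{corollary}

For instance, let $D$ be a simple manifold of dimension at least two and $N$ any closed connected oriented manifold. With the deadline $\dist+\varepsilon$, Corollary \ref{C1} applies to every warped product $(D\times N,\ g_D+a^2g_N)$, where $0<a\in C^\infty(D)$; see sec.~3.5. Such manifolds may have trapped rays and conjugate points.

One might hope that admissibility of a path is enough by itself. It is not.

\begin{theorem}\label{T3}
For every $\varepsilon>0$ there are nonisometric manifolds $\Omega$, $\wt\Omega$ with common boundary whose responses agree before $\dist+\varepsilon$, although each point of either manifold lies on a shortest path between two boundary points.
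\end{theorem}

\subsection{Comments}
\begin{itemize}
\item The boundary control (BC) method originates in \cite{B87,BK}; see \cite{B07,KKL} for accounts of it. For the Maxwell system the closest results are \cite{BD,KLS}. All of them require records long enough for an echo to return from the point being recovered. The results \cite{LO,KKLO} on separated sources and receivers also use long records, together with controllability or spectral conditions. The recent solution of the anisotropic Calder\'on problem \cite{OA} concerns zero-frequency data, which short records do not provide.

\item Michel \cite{Mi} conjectured that $\dist|_{\Gamma\times\Gamma}$ determines a simple manifold. This is known within a conformal class \cite{MR}, for $n=2$ \cite{PU}, near generic metrics \cite{SU}, near the flat metric \cite{BI}, and under a convex foliation condition \cite{SUV}. See \cite{St,Yi} for recent work. As far as we know, the conjecture is open for $n\ge3$, and Theorem \ref{T1} is new in these dimensions even for $k=0$ and $\sigma=\Gamma$.

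\item Time windows counted from the first arrival occur in the work of Romanov; see for example \cite{Ro}, which treats nearly constant isotropic media. They are also used in seismic imaging \cite{SLBS}.

\item Several of our tools are borrowed. The local step (secs.~1.2, 1.3, 2.3, 3.2) adapts the caps of \cite{B07,BD} and the comparison of domains of influence in \cite{LO,HLOS}. Moving sources and receivers through a known region by unique continuation is a familiar device \cite{KKL,HKO}. Deforming curves towards the boundary is the scheme of the analytic support theorems \cite{BQ,KS}, and continuation along families of geodesics is used on surfaces in \cite{St}.

The new point is Lemma \ref{Lecho}. A transmission record gives a short echo experiment at every point of an already known path. The duration of this experiment does not depend on how thin the known neighborhood of the path is.

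\item We prove uniqueness only, with no stability estimate. The proof needs $\varepsilon>0$, so it does not settle Michel's conjecture. It also uses the fact that there is a single wave speed, so birefringent media are not covered.
\end{itemize}

\section{Geometry}

\subsection{Manifolds $\Omega$ and $\wt\Omega$}
Distances are always infima of lengths of paths in the manifold in question. We put $\Int\Omega:=\Omega\setminus\Gamma$ and
$$\beta(z):=\dist(z,\Gamma),\qquad \Omega^s[A]:=\{z\mid \dist(z,A)<s\},\qquad B(p,s):=\Omega^s[\{p\}].$$
A tilde marks the corresponding objects of $\wt\Omega$. Near $\Gamma$ we use the {\it semigeodesic coordinates} $(\gamma,s)$, where $\gamma$ is the nearest boundary point and $s=\beta$.

Extend $\Omega$ and $\wt\Omega$ to closed Riemannian $n$-manifolds. Fix $r_0>0$ such that $4r_0$ is smaller than the injectivity radii of these extensions, the diameters of $\Omega$ and $\wt\Omega$, and the widths of their semigeodesic collars.

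\subsection{Caps}
For $S\subset\Omega$, $\gamma\in\overline S$ and $s>0$ define
$$X(S,\gamma,s):=\{z\in\Omega\mid \dist(z,\gamma)\le s\le\dist(z,S)\}.$$
If sets $A_\eta\ni\gamma$ shrink to $\gamma$ as $\eta\downarrow0$, then the compact {\it caps}
\begin{equation}\label{cap}
\overline{\Omega^s[A_\eta]}\setminus\Omega^{s-\eta}[S]
\end{equation}
decrease to $X(S,\gamma,s)$.

\begin{lemma}\label{Lcaps}
{\rm(a)} Let $S\subset\Gamma$ be open and $y\in S$. If $(\gamma,s)$ is close to $(y,0)$, then $X(S,\gamma,s)$ is the single point with semigeodesic coordinates $(\gamma,s)$.

{\rm(b)} Let $p\in\Int\Omega$, $0<\rho<\min\{r_0,\beta(p)\}$, $S=B(p,\rho)$ and $\gamma=\exp_p\rho v$ with $|v|=1$. If $\rho+s<\min\{r_0,\beta(p)\}$, then $X(S,\gamma,s)=\{\exp_p(\rho+s)v\}$. If $v$ is the direction of a shortest path to $\Gamma$ and $\rho+s>\beta(p)$, then $X(S,\gamma,s)=\emptyset$.
\end{lemma}

\pf (a) Let $z\in X$. Boundary points within distance $s$ of $z$ are within $2s$ of $\gamma$, so they lie in $S$. Hence $\beta(z)=s=\dist(z,\gamma)$, and $z$ has coordinates $(\gamma,s)$. The converse is clear.

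(b) A point belongs to $X$ exactly when it is the end of a shortest path of length $\rho+s$ that starts at $p$ and passes through $\gamma$. Such a path follows $\exp_p tv$ until it meets $\Gamma$. This gives the first claim. In the second case the path meets $\Gamma$ at a right angle. Any prolongation then has a corner that can be cut, so it is not shortest. \hfill$\square$

\subsection{Metric via distance functions}
\begin{lemma}\label{Lmetric}
Let $\Psi$ be a diffeomorphism of a neighborhood of $z\in\Int\Omega$ onto an open subset of $\Int\wt\Omega$. Let $A$ be one of the following sets:

{\rm(a)} a neighborhood in $\Gamma$ of the boundary point nearest to $z$, where $\beta(z)<r_0$;

{\rm(b)} a neighborhood of a point $p$ with $0<\dist(p,z)<\min\{r_0,\beta(p)\}$.

\noindent Suppose that for each $a\in A$ there is $\wt a\in\wt\Omega$ such that $\dist(a,\cdot)=\dist(\wt a,\Psi(\cdot))$ near $z$. Then $\Psi^*\wt g=g$ at $z$.
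\end{lemma}

\pf The geodesics issued from $z$ in a suitable open set of directions reach points $a\in A$ within length $r_0$. Until then they stay in $\Int\Omega$, and in case (a) they arrive transversally. For these $a$, the function $\dist(a,\cdot)$ coincides near $z$ with the distance in the closed extension. So it is smooth there, and its differentials at $z$ fill an open subset of the unit cosphere of $g$.

A distance function has unit gradient wherever it is smooth in the interior. Hence these covectors are unit for $\Psi^*\wt g$ as well. Two quadratic forms that agree on an open cone are equal. \hfill$\square$

\subsection{Manifold of germs}
Let $\G$ be the set of all germs of local isometries from $\Omega$ to $\wt\Omega$. If $\hat p$ is the germ of $\Phi$ at $p$, we put
$$\pi(\hat p):=p,\qquad \wt\pi(\hat p):=\wt p:=\Phi(p).$$
The germs of one map $\Phi$ over an open set form a {\it sheet}, and the sheets are a base of the topology of $\G$.

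Two local isometries on a connected open set coincide once they coincide on a nonempty open subset. Therefore $\G$ is Hausdorff. Its components are Riemannian manifolds, possibly incomplete and with boundary, and $\pi,\wt\pi$ are local isometries. The distance between different components is $+\infty$. Continuous sections of $\pi$ over open sets are the same thing as local isometries.

A lift of a path to $\G$ is determined by its initial germ. If all paths of a continuous family with a common initial point have lifts starting at the same germ, then the lifts form a continuous family. This is the usual monodromy argument \cite[\S4]{Fo}.

A germ at $y\in\Gamma$ is {\it pinned} if it is the identity on $\Gamma$. There is at most one such germ at $y$, because it must preserve semigeodesic coordinates. Thus {\it a path is matched if and only if it has a lift with pinned ends}, and this lift is unique.

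We orient $\G$ by $\pi$. The two manifolds induce the same orientation on $\Gamma$, so $\wt\pi$ preserves orientation on each component containing a pinned germ.

\subsection{Plan}
Let $c$ be a matched admissible path, shorter than the deadline by $\eta$. The two media coincide in a tube around $c$, but this tube may be very thin.
\begin{itemize}
\item By unique continuation inside the tube, we move first the receiver and then the source to an interior point $p$ of $c$. This costs the time $|c|$ and leaves echo data of duration $\eta$ at $p$.
\item By the BC method, these data extend the isometry to a ball around $p$. Its radius depends on $\eta$ but not on the tube.
\item These balls contain all paths near $c$. After checking the endpoints, we conclude that the nearby paths are matched too.
\end{itemize}

\section{Dynamics}

\subsection{Sources and records}
Let $(\cdot,\cdot)$ be the $L_2$ product of forms. The Green formula reads
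$$(du,w)-(u,\delta w)=\int_\Gamma\iota^*u\wedge\iota^*\star w .$$

A {\it source} is a pair $F=(f,\psi)$, where $f$ is a control and $\psi$ is a smooth time-dependent $(k+1)$-form compactly supported in $\R\times\Int\Omega$. Its wave $e^F$ solves
\begin{equation}\label{source}
e_{tt}+\delta de=\delta\psi,\qquad \iota^*e=f,
\end{equation}
and vanishes for $t\ll0$. It is standard that $e^F$ exists, is unique and smooth, satisfies $\delta e^F=0$, and spreads from the support of $F$ with speed at most one. One obtains it by solving the wave equation for the Hodge Laplacian with the additional boundary condition $\iota^*\delta e=0$; see \cite{Sch} for the elliptic theory.

For a smooth $k$-form $e$ and the value $F=(f,\psi)$ of a source at a fixed time, put
$$\langle e,F\rangle:=(de,\psi)-\int_\Gamma f\wedge\iota^*\star de .$$
Accordingly, the {\it record} of $e$ on an open subset of $\Int\Omega$ is $de$, and its record on an open subset of $\Gamma$ is $\iota^*\star de$.

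If $e,e'$ are any smooth solutions of \eqref{source} with sources $F,F'$, the Green formula gives the Blagoveshchenskii identity
\begin{equation}\label{Blag}
(\partial_t^2-\partial_{t'}^2)\,\big(e(t),e'(t')\big)=\langle e'(t'),F(t)\rangle-\langle e(t),F'(t')\rangle .
\end{equation}
Take $e=e^F$, $e'=e^{F'}$ and integrate over the line $t+t'=\tau$. On this line the left side is the derivative of a compactly supported function. We get the {\it reciprocity relation}
\begin{equation}\label{recip}
\int_\R\langle e^F(t),F'(\tau-t)\rangle\,dt=\int_\R\langle e^{F'}(t),F(\tau-t)\rangle\,dt .
\end{equation}

\subsection{Unique continuation}
We use Tataru's theorem \cite{Ta}, extended to systems with scalar principal part in \cite{EINT}, in the following standard form.

\begin{proposition}\label{PT}
Let $N$ be a smooth Riemannian manifold without boundary, and let $-\infty\le t_1<t_2\le\infty$. Let a time-dependent form $u\in L_{2,\rm loc}$ solve
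$$u_{tt}+(d\delta+\delta d)u=0\qquad\text{in }(t_1,t_2)\times N .$$
If $u=0$ in $(t_1,t_2)\times Q$ for an open set $Q\subset N$, then $u=0$ in the region
\begin{equation}\label{cone}
t_1+\dist(z,Q)<t<t_2-\dist(z,Q).
\end{equation}
\end{proposition}

The passage from the local theorem to \eqref{cone} is explained in \cite{KKL,KOP}. It takes place near a single compact path, so $N$ need not be complete. Smoothing in time reduces weak solutions to smooth ones.

\begin{corollary}\label{CU}
Let $N$ be an oriented Riemannian manifold, possibly incomplete and with boundary. Let $w$ be a smooth solution of $w_{tt}+\delta dw=0$ in $(t_1,t_2)\times N$. Suppose that its record vanishes on $(t_1,t_2)\times Q$, where $Q$ is open in $\Int N$ or in $\partial N$. In the latter case suppose also that $\iota^*w=0$ there. Then $dw=0$ in the region \eqref{cone}.

If moreover $t_1=-\infty$ and $w=0$ for $t\ll0$, then $w=0$ for $t<t_2-\dist(z,Q)$.
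\end{corollary}

\pf The form $u=dw$ solves the equation of Proposition \ref{PT} in the interior. Paths in $N$ can be pushed into the interior with an arbitrarily small increase in length. This settles the case $Q\subset\Int N$.

If $Q\subset\partial N$, enlarge $N$ across a small part of $Q$ and extend $w$ by zero. By the Green formula and the two boundary conditions, the extension is a weak solution, so Proposition \ref{PT} applies again.

The last claim holds because $w_{tt}=-\delta dw=0$ in the region considered. \hfill$\square$

\subsection{Reachable sets}
Fix $r>0$. For $0<s\le r$ and a set $A$ open in $\Int\Omega$ or in $\Gamma$, let $\U^s[A]$ be the $L_2$ closure of the set of all $e^F(r)$ with $F$ supported in $(r-s,\infty)\times A$. Its elements are coclosed in $\Int\Omega$ and supported in $\overline{\Omega^s[A]}$.

The next lemma is the usual approximate controllability; compare \cite{BD,KLS}.

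\begin{lemma}\label{Lcontrol}
If $u\perp\U^s[A]$, then $du=0$ in $\Omega^s[A]\setminus\Gamma$. Consequently, $\U^s[A]$ contains $\delta\psi$ for every smooth $(k+1)$-form $\psi$ compactly supported in $\Omega^s[A]\setminus\Gamma$.
\end{lemma}

\pf Elements of the closure of $d\,C_c^\infty(\Int\Omega)$ are closed and orthogonal to all waves. So we may assume that $u$ is orthogonal to this subspace. Its orthogonal complement has a basis of smooth eigenforms of the Hodge Laplacian $\Delta$ that are coclosed and satisfy $\iota^*u=0$ \cite{Sch}. Put
$$v(t):=\Delta^{-1/2}\sin(t\Delta^{1/2})\,u .$$
Let $\chi\in C_c^\infty(-\eta,\eta)$ be even, with integral one. The time convolution $\chi*v$ is a smooth solution of \eqref{source} with zero source, and it is odd in $t$.

Let $G$ be a source, odd in $t$ and supported in $(\eta-s,s-\eta)\times A$. Put $F(t):=(\chi*G)(t-r)$. We claim that
$$\int_\R\langle(\chi*v)(t),G(t)\rangle\,dt=-2\,(e^F(r),u).$$
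For an eigenform $u$, the left side equals $2\int_{-\infty}^r\langle v(t-r),F(t)\rangle\,dt$. By \eqref{Blag}, this integrand is the derivative of $(e^F_t(t),v(t-r))-(e^F(t),v_t(t-r))$, which gives the claim. Both sides are continuous in $u\in L_2$, so it holds in general.

By hypothesis the right side is zero. As $\chi*v$ is odd, its record on $A$ vanishes for $|t|<s-\eta$. Corollary \ref{CU} gives $d(\chi*v_t)(0)=0$ in $\Omega^{s-\eta}[A]$. It remains to let $\eta\to0$. \hfill$\square$

\section{Inverse problem}

\subsection{Agreement time}
A {\it port} is either an open subset of $\Gamma$, or an open subset of $\Int\Omega$ together with an isometry onto an open subset of $\Int\wt\Omega$. A port is thus a place common to both manifolds. Points $a$, subsets $A$ and sources $F$ in it have counterparts $\wt a,\wt A,\wt F$ in $\wt\Omega$, and records on it can be compared.

We say that ports $P,Q$ {\it agree up to time $\tau$} if, for every source $F$ supported in $(0,\infty)\times P$, the records of $e^F$ and $\wt e^{\,\wt F}$ on $Q$ coincide for $t<\tau$. Equivalently, the left side of \eqref{recip} has the same value in both manifolds for all sources $F$ in $P$ and $F'$ in $Q$ supported in $t>0$. By \eqref{recip}, this relation is symmetric in $P$ and $Q$.

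A {\it site} is a point of $\Gamma$ or an interior point of $\G$. For sites $a,b$ let
$$T(a,b)\in[0,\infty]$$
be the supremum of those $\tau$ for which some ports around $a$ and $b$ agree up to time $\tau$. The function $T$ is symmetric and lower semicontinuous. The hypothesis of Theorem \ref{T2} implies
\begin{equation}\label{Tphi}
T(x,y)\ge\phi(x,y),\qquad x,y\in\Gamma .
\end{equation}

\subsection{Short echoes}
\begin{lemma}\label{Lwavecaps}
Let a port $P$ agree with itself up to time $2r$, where $r\le r_0$. Let $S\subset P$ be open, $\gamma\in P\cap\overline S$, $0<s<r$, and $\wt z\in\wt X(\wt S,\wt\gamma,s)$. Then $X(S,\gamma,s)\ne\emptyset$. If $X(S,\gamma,s)=\{z\}$, then
\begin{equation}\label{ineq}
\dist(\wt a,\wt z)\le\dist(a,z)\qquad\text{for all } a\in P \text{ with }\dist(a,z)<r .
\end{equation}
\end{lemma}

\pf For sources in $(0,\infty)\times P$, solve \eqref{Blag} by d'Alembert's formula. This expresses $(e^F(r),e^{F'}(r))$ through the records on $P$ at times less than $2r$. Hence the correspondence $e^F(r)\mapsto\wt e^{\,\wt F}(r)$ extends to a linear isometry $U$. It maps $\U^{s'}[A]$ onto $\wt\U^{s'}[\wt A]$ for all open $A\subset P$ and all $s'\le r$.

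Let $D,D_1,D_2$ be three sets of the form $\Omega^{s'}[A]$ with such $A$ and $s'$; we allow $D_2=\emptyset$. Suppose $\overline D\ne\Omega$. We claim that
\begin{equation}\label{incl}
\overline D\subset D_1\cup D_2\quad\Longrightarrow\quad \wt D\subset\overline{\wt D_1\cup\wt D_2}.
\end{equation}
Otherwise, take a nonzero form $\delta\psi$ with $\psi$ compactly supported in the part of $\wt D\setminus\Gamma$ outside that closure. By Lemma \ref{Lcontrol}, it belongs to the reachable space of $\wt D$. It is orthogonal to those of $\wt D_1$ and $\wt D_2$, by its support.

The form $u=U^{-1}\delta\psi$ is then nonzero, coclosed and supported in $\overline D$. By Lemma \ref{Lcontrol} it is closed in $(D_1\cup D_2)\setminus\Gamma$, and therefore in all of $\Int\Omega$. So $u$ is a time-independent solution of the equation in Proposition \ref{PT} that vanishes on an open set. Hence $u=0$, and this contradiction proves \eqref{incl}.

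Now take $D=\Omega^s[A_\eta]$ and $D_1=\Omega^{s-\eta}[S]$, where the $A_\eta\subset P$ are neighborhoods shrinking to $\gamma$. For small $\eta$ we have $\overline D\ne\Omega$, by the choice of $r_0$. The point $\wt z$ lies in the closure of $\wt D$ but not in that of $\wt D_1$.

If $X=\emptyset$, the cap \eqref{cap} is empty for small $\eta$. This contradicts \eqref{incl} with $D_2=\emptyset$.

If $X=\{z\}$, take $D_2=\Omega^{s'}[A']$, where $\dist(a,z)<s'<r$ and $A'\subset P$ is a neighborhood of $a$. For small $\eta$ the cap lies in $D_2$. Then \eqref{incl} gives $\dist(\wt z,\wt A')\le s'$. Shrinking $A'$ and $s'$ yields \eqref{ineq}. \hfill$\square$

\medskip
The two manifolds play symmetric roles. So when $X$ and $\wt X$ are both single points, \eqref{ineq} is an equality.

\begin{lemma}\label{Llocal}
{\rm(a)} If $y\in\Gamma$ and $T(y,y)>0$, then there is a pinned germ at $y$.

{\rm(b)} Let $\hat p$ be an interior germ with $T(\hat p,\hat p)>2r$, where $0<r\le r_0$. Then
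$$\min\{r,\beta(p)\}=\min\{r,\wt\beta(\wt p)\}=:b,$$
and $\hat p$ extends to an isometry of $B(p,b)$ onto $\wt B(\wt p,b)$.
\end{lemma}

\pf (a) Choose a boundary port $S\ni y$ that agrees with itself up to a positive time. Let $\Psi$ identify points with equal semigeodesic coordinates. By Lemmas \ref{Lcaps}(a) and \ref{Lwavecaps},
$$\dist(a,z)=\dist(a,\Psi(z))$$
for all $a\in\Gamma$ and $z\in\Int\Omega$ near $y$, the right side being measured in $\wt\Omega$. By Lemma \ref{Lmetric} and continuity, $\Psi$ is an isometry near $y$.

(b) Let $b,\wt b$ be the two minima, and suppose $b<\wt b$. Then $b=\beta(p)$. In Lemma \ref{Lcaps}(b), take $\rho$ small, $v$ the direction of a shortest path to $\Gamma$, and $b<\rho+s<\wt b$. Then $X$ is empty and $\wt X$ is not, contrary to Lemma \ref{Lwavecaps}. By symmetry, $b=\wt b$.

Let $\Phi$ represent $\hat p$, and put $\Psi:=\exp_{\wt p}\circ\, D\Phi_p\circ\exp_p^{-1}$ on $B(p,b)$. This diffeomorphism onto $\wt B(\wt p,b)$ equals $\Phi$ near $p$. Lemmas \ref{Lcaps}(b) and \ref{Lwavecaps} give
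$$\dist(a,z)=\dist(\Phi(a),\Psi(z))$$
whenever $z\in B(p,b)\setminus\{p\}$, $a$ is near $p$, and $\dist(a,z)<r$. Now apply Lemma \ref{Lmetric}. \hfill$\square$

\subsection{From transmission to echo}
For a source $F$ in a port, consider the difference of the two waves on the manifold of germs:
$$w^F:=\pi^*e^F-\wt\pi^*\wt e^{\,\wt F}.$$

\begin{lemma}\label{Lecho}
Let $\hat x,\hat y$ be pinned germs at $x,y\in\Gamma$, and let $\hat p$ be a germ. Suppose that all three lie in one component of $\G$.

{\rm(a)} Let $\tau<T(x,y)-\dist(\hat x,\hat p)$. Then there are neighborhoods $\sigma\subset\Gamma$ of $y$ and $V\subset\G$ of $\hat p$ such that $w^f=0$ in $(-\infty,\tau)\times V$ for all controls $f$ supported in $(0,\infty)\times\sigma$.

{\rm(b)} If $\hat p$ is interior, then
\begin{equation}\label{key}
T(\hat p,\hat p)\ \ge\ T(x,y)-\dist(\hat x,\hat p)-\dist(\hat p,\hat y).
\end{equation}
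\end{lemma}

\pf (a) The form $w^f$ solves $w_{tt}+\delta dw=0$ on all of $\R\times\G$. On $\partial\G$ near $\hat x$ we have $\pi=\wt\pi$, so there
$$\iota^*w^f=f-f=0,\qquad \iota^*\star dw^f=Rf-\wt Rf .$$
Choose $\tau'$ with $\tau+\dist(\hat x,\hat p)<\tau'<T(x,y)$. For small $\sigma$, the last expression vanishes on a fixed neighborhood of $x$ for $t<\tau'$. Apply Corollary \ref{CU} on $\G$.

(b) By (a) and the symmetry of $T$,
\begin{equation}\label{half}
T(\hat p,y)\ge T(x,y)-\dist(\hat x,\hat p).
\end{equation}
We now place the source at $\hat p$ and move the receiver from $\hat y$. The two sources cancel in the equation for $w^F$ near $\hat p$. They need not cancel near the points of
$$Z:=\big(\pi^{-1}(p)\cup\wt\pi^{-1}(\wt p)\big)\setminus\{\hat p\},$$
so we must avoid this set.

The set $Z$ is closed and discrete, and $n\ge2$. Hence for any $\ell>\dist(\hat y,\hat p)$ there is a path from $\hat y$ to $\hat p$ of length less than $\ell$ that misses $Z$. Let $N$ be a relatively compact neighborhood of this path with $\overline N\cap Z=\emptyset$.

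Let $(P,\Phi)$ be a small port around $\hat p$. By compactness of $\overline N$, both $N\cap\pi^{-1}(P)$ and $N\cap\wt\pi^{-1}(\Phi(P))$ coincide with the sheet of $\Phi$ over $P$. So for sources $F$ in $(0,\infty)\times P$, the form $w^F$ solves the homogeneous equation on $\R\times N$. It also satisfies $\iota^*w^F=0$.

Let $\tau<T(\hat p,y)$. If $P$ is small enough, the record of $w^F$ vanishes on a fixed boundary neighborhood of $\hat y$ for $t<\tau$. Corollary \ref{CU} on $N$ shows that $w^F$ vanishes on a fixed neighborhood of $\hat p$ for $t<\tau-\ell$. Therefore
$$T(\hat p,\hat p)\ge T(\hat p,y)-\dist(\hat y,\hat p).$$
Together with \eqref{half}, this is \eqref{key}. \hfill$\square$

\medskip
We can now thicken the known region by a definite amount, up to and including the boundary.

\begin{lemma}\label{Lthick}
For each $\eta>0$ there is $\rho=\rho(\eta,\Omega,\wt\Omega)>0$ with the following property. If $\hat x,\hat y$ are pinned and a germ $\hat p$ satisfies
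$$\dist(\hat x,\hat p)+\dist(\hat p,\hat y)+\eta<T(x,y),$$
then $\hat p$ extends to a local isometry $B(p,\rho)\to\wt\Omega$.
\end{lemma}

\pf Put $r:=\min\{r_0,\eta/5\}$. Cover $\Omega$ by finitely many coordinate neighborhoods $W$ that are convex in their coordinates, and in which all coordinate segments are shorter than $r$. Those meeting $\Gamma$ are taken of the form $\omega\times[0,s_0)$ in semigeodesic coordinates. Choose $\rho$ so that every ball of radius $\rho$ lies in some $W$.

Let $B(p,\rho)\subset W$. On a small connected sheet through $\hat p$, choose an interior germ $\hat q$ with $\dist(\hat q,\hat p)<r/2$. By \eqref{key}, every interior germ $\hat z$ with $\dist(\hat z,\hat q)<r$ satisfies
$$T(\hat z,\hat z)>\eta-3r\ge2r .$$
So Lemma \ref{Llocal}(b) applies to all these germs.

Consider the segment from $q$ to a point of $W\setminus\Gamma$. On it, $\beta$ has a positive lower bound. Thus each germ on a partial lift of the segment from $\hat q$ extends to a ball of a fixed radius, and the whole segment lifts. By sec.~1.4, the ends of these lifts form a continuous section. In other words, $\hat q$ extends to a local isometry $\Phi:W\setminus\Gamma\to\Int\wt\Omega$.

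Suppose that $W$ meets $\Gamma$. Then $\beta<r$ on $W$, and Lemma \ref{Llocal}(b) gives $\wt\beta\circ\Phi=\beta$. So $\Phi$ carries $\nabla\beta$ to $\nabla\wt\beta$. In semigeodesic coordinates this means
$$\Phi(\gamma,s)=(\kappa(\gamma),s),$$
where $\kappa$ is a local diffeomorphism. The same formula extends $\Phi$ to a local isometry on $W$.

In either case $\Phi$ has the germ $\hat q$ at $q$, and hence the germ $\hat p$ at $p$. \hfill$\square$

\subsection{Moving an endpoint}
The isometries just obtained send $\Gamma$ into $\Gamma$. We must check that they do not displace the sensors.

\begin{lemma}\label{Lend}
Let $\hat x,\hat y$ be pinned, and let $\hat x'$ be a germ at $x'\in\Gamma$ such that
$$\dist(\hat y,\hat x')+\dist(\hat x',\hat x)<T(x,y),\qquad \dist(\hat y,\hat x')<T(x',y).$$
Then $\hat x'$ is pinned.
\end{lemma}

\pf Let $\kappa$ be the restriction to $\Gamma$ of a representative of $\hat x'$. It preserves orientation. The hypotheses remain true for the boundary germs near $\hat x'$, so it suffices to prove $\kappa(x')=x'$. Suppose that this fails.

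Choose $\tau$ with
$$\dist(\hat y,\hat x')<\tau<\min\{T(x,y)-\dist(\hat x,\hat x'),\ T(x',y)\}.$$
There are boundary neighborhoods $\sigma\ni y$ and $\sigma'\ni x'$ such that
\begin{equation}\label{two}
\kappa^*\wt Rf=Rf=\wt Rf\qquad\text{on }(-\infty,\tau)\times\sigma'
\end{equation}
for all $f$ supported in $(0,\infty)\times\sigma$. The first equality comes from Lemma \ref{Lecho}(a), and the second from the definition of $T(x',y)$.

The distance in $\wt\Omega$ from $y$ to $\kappa(x')$ is at most $\dist(\hat y,\hat x')<\tau$. So there is an open set $Q\subset\sigma$ whose closure contains neither $x'$ nor $\kappa(x')$, and whose distance $\ell$ from $\kappa(x')$ in $\wt\Omega$ is less than $\tau$. Shrink $\sigma'$ so that $Q$, $\sigma'$ and $\kappa(\sigma')$ are pairwise disjoint.

For a control $f'$ supported in $(0,\infty)\times\sigma'$, put $f'':=f'-\kappa_*f'$. By \eqref{two} and reciprocity \eqref{recip} in $\wt\Omega$, we have $\wt Rf''=0$ on $Q$ for $t<\tau$. Also $f''=0$ on $Q$. Corollary \ref{CU} now shows that $\wt e^{\,f''}$ vanishes at $\kappa(x')$ for $t<\tau-\ell$.

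But its boundary value at that point is $-\kappa_*f'$. Hence $f'(t,x')=0$ for $0<t<\tau-\ell$, which is impossible since $f'$ is arbitrary. \hfill$\square$

\subsection{Sweeping}
We now assemble the proofs of Theorem \ref{T2}, Corollary \ref{C1} and Theorem \ref{T1}.
\smallskip

\noindent{\bf Step 1}\ \ If the constant path at $y$ is admissible, then $T(y,y)>0$ by \eqref{Tphi}. Lemma \ref{Llocal}(a) shows that this path is matched.
\smallskip

\noindent{\bf Step 2}\ \ Let $\{c_\lambda\}$ be an admissible family, and fix $\lambda_0\in K$. Choose $\tau,\eta>0$ with
$$|c_{\lambda_0}|+\eta<\tau<\phi(c_{\lambda_0}(1),c_{\lambda_0}(0)).$$
Take $\rho<\eta$ as in Lemma \ref{Lthick}. There is a neighborhood $K_0$ of $\lambda_0$ such that, for all $\lambda,\lambda'\in K_0$ and $s\in[0,1]$,
\begin{equation}\label{near}
|c_\lambda|<\tau-\eta,\qquad T(c_\lambda(1),c_{\lambda'}(0))>\tau,\qquad \dist(c_\lambda(s),c_{\lambda'}(s))<\rho/2 .
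\end{equation}

Suppose that $c_\lambda$ is matched for one $\lambda\in K_0$. Let $\hat c_\lambda$ be its lift, running from $\hat y$ to $\hat x$. Lifting preserves length, so Lemma \ref{Lthick} applies to each germ $\hat c_\lambda(s)$. It extends this germ to a section $\Sigma_s$ of $\pi$ over $B(c_\lambda(s),\rho)$.

For $s'$ near $s$, the sections $\Sigma_s$ and $\Sigma_{s'}$ are both defined on the connected set $B(c_\lambda(s),3\rho/4)$. They agree at $c_\lambda(s')$, and hence on this whole set. Therefore
\begin{equation}\label{lift}
\hat c_{\lambda'}(s):=\Sigma_s(c_{\lambda'}(s))
\end{equation}
is a lift of $c_{\lambda'}$, continuous in $(\lambda',s)\in K_0\times[0,1]$.
\smallskip

\noindent{\bf Step 3}\ \ The ends $\hat y',\hat x'$ of the lift \eqref{lift} are within $\rho/2$ of $\hat y,\hat x$ respectively. Hence
$$\dist(\hat y,\hat x')+\dist(\hat x',\hat x)<|c_\lambda|+\rho<\tau .$$
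By \eqref{near} and Lemma \ref{Lend}, the germ $\hat x'$ is pinned. Next,
$$\dist(\hat x',\hat y')+\dist(\hat y',\hat y)<|c_{\lambda'}|+\rho/2<\tau .$$
Since $T$ is symmetric, Lemma \ref{Lend} applies to the pinned pair $\hat y,\hat x'$ and shows that $\hat y'$ is pinned.

Thus either all or none of the paths $c_\lambda$, $\lambda\in K_0$, are matched. As $K$ is connected, Theorem \ref{T2} is proved.
\smallskip

\noindent{\bf Step 4}\ \ In the setting of Corollary \ref{C1}, all the paths are matched. Their lifts are unique, so by \eqref{lift} they form a continuous map $K\times[0,1]\to\G$. It sends each fiber of $(\lambda,s)\mapsto c_\lambda(s)$ into a discrete fiber of $\pi$. Since the former fibers are connected, the map is constant on them.

A continuous surjection of compact Hausdorff spaces is a quotient map. So we obtain a continuous section over $\Omega$, that is, a local isometry $\Phi:\Omega\to\wt\Omega$. It is the identity on $\Gamma$, because every boundary point is an end of one of the paths.

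By compactness and connectedness, $\Phi$ is a covering. A point of $\Gamma$ has only boundary preimages, hence exactly one. So $\Phi$ is an isometry, and Corollary \ref{C1} is proved.
\smallskip

\noindent{\bf Step 5}\ \ For Theorem \ref{T1}, let $\phi$ be the $g_0$-distance plus $\varepsilon$ on $\Gamma\times\sigma$, and zero elsewhere. The first assertion of the theorem is the case $g_0=g$.

A simple manifold is a ball, so $K:=\Gamma$ is connected. Fix $y\in\sigma$, and let $c_x:[0,1]\to\Omega$ be the $g_0$-geodesic from $y$ to $x\in\Gamma$. Since $g\le g_0$, these paths form an admissible family, and $c_y$ is constant.

Each point other than $y$ equals $c_x(s)$ for exactly one pair $(x,s)$. The fiber over $y$ is the connected set $(\Gamma\times\{0\})\cup(\{y\}\times[0,1])$. So Corollary \ref{C1} applies, and Theorem \ref{T1} follows. \hfill$\square$
\medskip

For the warped products of sec.~0.2, use the paths $s\mapsto(c_x(s),q)$ with $(x,q)\in\partial D\times N$, where the $c_x$ are the geodesics of $D$ from one boundary point. These paths are shortest, because the projection to $D$ does not increase length.

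\subsection{Paths that do not contract}
It remains to prove Theorem \ref{T3}. Warped cylinders are a known source of nonuniqueness for elliptic problems with separated sensors \cite{DKN}. Here we slide a warped layer along a flat cylinder.

Let $\mathbb T$ be a flat $(n-1)$-torus of diameter $D$. Let $a>0$ be smooth on $\R$, with $a-1$ nonzero and compactly supported in $(0,1)$. Choose $L$ with $2L-4>D+\varepsilon$. On $\mathbb T\times[-L,L]$ consider the metrics
$$g_j=dz^2+a(z-j)^2g_{\mathbb T},\qquad j=0,1 .$$
They are not isometric, since the distances from the boundary to the support of the curvature are different. The vertical segments are shortest paths, and they fill the cylinder.

For $x,y$ on the same end, $\dist(x,y)\le D$. Both kernels coincide with that of the flat cylinder for $t<2L-4$, which is enough. For $x,y$ on opposite ends, $\dist(x,y)\le2L+D$. So it suffices to show that the transmitted records agree for $t<4L-4$. By reciprocity and density, we may take the control $f$ on the end $z=-L$, supported in $t>0$, and consisting of a single Fourier mode of $\mathbb T$.

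In a flat region, a solution of \eqref{sys1}, \eqref{sys2} is coclosed. For our mode, its Cartesian components therefore satisfy $u_{tt}-u_{zz}+m^2u=0$, where $m$ is the length of the wave vector. On a flat half-cylinder $z\ge z_0$ this gives
\begin{equation}\label{shift}
u(\cdot,z+1)=H*u(\cdot,z).
\end{equation}
Here $*$ is convolution in time, and $H$ is the causal scalar distribution with Laplace transform $\exp(-\sqrt{\zeta^2+m^2})$.

Let $u$ be the wave produced by $f$ in the flat half-cylinder $z\ge-L$. Put $E_ju:=u+u_j$, where $u_j$ vanishes for $t\ll0$ and solves
$$(\partial_t^2+\delta_{g_j}d)\,u_j=-(\delta_{g_j}-\delta_{\rm flat})\,du\qquad\text{on }\mathbb T\times\R .$$
The right side is supported in the warped layer. The operators $E_j$ commute with causal time convolutions. A unit shift in $z$ turns $E_1$ into $E_0$. Apply \eqref{shift} first to $u$ and then to $E_0u$. For $z\ge1$ we get
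$$(E_1u)(\cdot,z+1)=E_0(H*u)(\cdot,z)=H*(E_0u)(\cdot,z)=(E_0u)(\cdot,z+1).$$
Thus $E_0u=E_1u$ for $z\ge2$.

Let $v$ be the wave in the flat half-cylinder $z\le L$ produced by the control $-\iota^*E_ju$ at $z=L$. It does not depend on $j$, and it vanishes for $t<3L-z$.

The true wave $e^f$ for $g_j$ differs from $E_ju+v$ by a wave with two sources. One acts at $z=-L$ at times $t\ge2L$. The other acts in $0\le z\le2$ at times $t\ge3L-2$. Neither is felt at $z=L$ before the time $4L-4$. So until then the record at $z=L$ does not depend on $j$. This proves Theorem \ref{T3}. \hfill$\square$
\medskip

In this example the vertical segments are admissible, but they join different components of $\Gamma$. No admissible family can contract them to a point.

\begin{thebibliography}{99}

\bibitem{B87} M.I.~Belishev. An approach to multidimensional inverse problems for the wave equation. {\em Dokl. Akad. Nauk SSSR}, 297 (1987), 524--527.

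\bibitem{B07} M.I.~Belishev. Recent progress in the boundary control method. {\em Inverse Problems}, 23 (2007), R1--R67.

\bibitem{BD} M.I.~Belishev, M.N.~Demchenko. Time-optimal reconstruction of Riemannian manifold via boundary electromagnetic measurements. arXiv:1101.5701.

\bibitem{BK} M.I.~Belishev, Y.V.~Kurylev. To the reconstruction of a Riemannian manifold via its spectral data (BC-method). {\em Comm. Partial Differential Equations}, 17 (1992), 767--804.

\bibitem{BQ} J.~Boman, E.T.~Quinto. Support theorems for real-analytic Radon transforms. {\em Duke Math. J.}, 55 (1987), 943--948.

\bibitem{BI} D.~Burago, S.~Ivanov. Boundary rigidity and filling volume minimality of metrics close to a flat one. {\em Ann. of Math.}, 171 (2010), 1183--1211.

\bibitem{DKN} T.~Daud\'e, N.~Kamran, F.~Nicoleau. Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets. {\em Ann. Inst. Fourier}, 69 (2019), 119--170.

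\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura, D.~Tataru. Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems. {\em Stud. Math. Appl.}, 31, North-Holland, 2002, 329--349.

\bibitem{Fo} O.~Forster. {\em Lectures on Riemann Surfaces}. Springer, 1981.

\bibitem{HLOS} T.~Helin, M.~Lassas, L.~Oksanen, T.~Saksala. Correlation based passive imaging with a white noise source. {\em J. Math. Pures Appl.}, 116 (2018), 132--160.

\bibitem{HKO} M.V.~de Hoop, P.~Kepley, L.~Oksanen. An exact redatuming procedure for the inverse boundary value problem for the wave equation. {\em SIAM J. Appl. Math.}, 78 (2018), 171--192.

\bibitem{KKL} A.~Katchalov, Y.~Kurylev, M.~Lassas. {\em Inverse Boundary Spectral Problems}. Chapman \& Hall/CRC, 2001.

\bibitem{KKLO} Y.~Kian, Y.~Kurylev, M.~Lassas, L.~Oksanen. Hyperbolic inverse problem with data on disjoint sets. arXiv:1602.03626.

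\bibitem{KS} V.~Krishnan, P.~Stefanov. A support theorem for the geodesic ray transform of symmetric tensor fields. {\em Inverse Probl. Imaging}, 3 (2009), 453--464.

\bibitem{KLS} Y.~Kurylev, M.~Lassas, E.~Somersalo. Maxwell's equations with a polarization independent wave velocity: direct and inverse problems. {\em J. Math. Pures Appl.}, 86 (2006), 237--270.

\bibitem{KOP} Y.~Kurylev, L.~Oksanen, G.P.~Paternain. Inverse problems for the connection Laplacian. {\em J. Differential Geom.}, 110 (2018), 457--494.

\bibitem{LO} M.~Lassas, L.~Oksanen. Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data on disjoint sets. {\em Duke Math. J.}, 163 (2014), 1071--1103.

\bibitem{Mi} R.~Michel. Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques. {\em Invent. Math.}, 65 (1981), 71--83.

\bibitem{MR} R.G.~Mukhometov, V.G.~Romanov. On the problem of finding an isotropic Riemannian metric in an $n$-dimensional space. {\em Dokl. Akad. Nauk SSSR}, 243 (1978), 41--44.

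\bibitem{OA} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch. Preprint, 2026, github.com/openai/math.

\bibitem{PU} L.~Pestov, G.~Uhlmann. Two dimensional compact simple Riemannian manifolds are boundary distance rigid. {\em Ann. of Math.}, 161 (2005), 1093--1110.

\bibitem{Ro} V.G.~Romanov. A stability estimate for a solution to a two-dimensional inverse problem of electrodynamics. {\em Siberian Math. J.}, 44 (2003), no.~4.

\bibitem{Sch} G.~Schwarz. {\em Hodge Decomposition: A Method for Solving Boundary Value Problems}. Lecture Notes in Math., 1607, Springer, 1995.

\bibitem{SLBS} J.~Sheng, A.~Leeds, M.~Buddensiek, G.T.~Schuster. Early arrival waveform tomography on near-surface refraction data. {\em Geophysics}, 71 (2006), U47--U57.

\bibitem{St} P.~Stefanov. Local and global lens rigidity and tensor tomography on Riemannian surfaces. arXiv:2612.40316.

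\bibitem{SU} P.~Stefanov, G.~Uhlmann. Boundary rigidity and stability for generic simple metrics. {\em J. Amer. Math. Soc.}, 18 (2005), 975--1003.

\bibitem{SUV} P.~Stefanov, G.~Uhlmann, A.~Vasy. Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge. {\em Ann. of Math.}, 194 (2021), 1--95.

\bibitem{Ta} D.~Tataru. Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem. {\em Comm. Partial Differential Equations}, 20 (1995), 855--884.

\bibitem{Yi} Y.~Yi. Rigidity of simple Riemannian manifolds from semidefinite boundary Hessians of distance difference functions. arXiv:2612.02842.

\end{thebibliography}
\end{document}
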